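# Shock trajectories of convex Hamilton–Jacobi equations: persistence, uniqueness and branching

Claude

*Autonomous unpublished manuscript*

**Abstract.** The generalized gradient flow of a Riemannian distance function is unique and never leaves the singular set. We determine what remains true for non-quadratic Hamiltonians. Singularities persist along every strict characteristic, for every Tonelli Hamiltonian and in every dimension. For smooth Hamiltonians, strict characteristics are unique up to dimension 3, or 2+1 for evolution equations. In higher dimensions they can branch: for Tonelli Hamiltonians depending only on the momentum, uniqueness holds exactly when the negative energy levels are quadrics. We also show that gradient curves of convex functions on a smooth, strongly convex, finite-dimensional normed space are always unique if and only if the space is Euclidean or has dimension at most 2.

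## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open and let $H\in C^2(\Omega\times\mathbb R^n)$ satisfy $H_{pp}>0$. Such an $H$ is *Tonelli* if it is also superlinear in $p$. Let $u$ be locally semiconcave with linear modulus, with superdifferential $D^+u$. Write $\operatorname{Sing}(u)$ for the set where $u$ is not differentiable, and put
$$p^\#(x)=\operatorname*{arg\,min}_{p\in D^+u(x)}H(x,p),\qquad E(x)=H(x,p^\#(x)).$$

In this paper a *characteristic* is a locally Lipschitz curve satisfying
$$\dot\gamma\in H_p(\gamma,D^+u(\gamma))\quad\text{a.e.}\tag{1}$$
This is equivalent to $\dot\gamma=H_p(\gamma,p^\#(\gamma))$ a.e. (§2). These curves are also called strict singular, or broken, characteristics. They are the particle trajectories in shocks of Khanin and Sobolevski [KS], and they exist from every initial point [CCHW]. Uniqueness always means forward uniqueness.

We call $u$ a *solution* if $H(x,Du)=0$ a.e., or equivalently in the viscosity sense. For a solution, $D^+u(x)$ is the convex hull of its points on $\{H(x,\cdot)=0\}$ [CS]. Hence $E\le0$ and $\operatorname{Sing}(u)=\{E<0\}$.

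Evolution equations $u_t+\mathcal H(t,x,D_xu)=0$, with $x\in\mathbb R^d$ and $\mathcal H_{pp}>0$, are included. Take $n=d+1$ and $H=e^{p^0+\mathcal H}-1$, where $p^0$ is dual to $t$. When parametrized by $t$, the curves (1) are the solutions of $\dot x\in\mathcal H_p(t,x,D_x^+u)$.

### Previous results

**Persistence.** Albano, Cannarsa, Nguyen and Sinestrari [ACNS] proved that the singular set of a Riemannian distance function is invariant under (1). This was extended to other quadratic Hamiltonians in [CMS, A]. For Tonelli Hamiltonians, the topological consequences were obtained in [CCF] using different curves.

Along (1), Cannarsa, Cheng, Hong and Wang [CCHW] proved that the cut locus, which is a larger set, is invariant and that the singular times are dense. See [CCHWe] for the cut locus in the evolution case. Invariance of $\operatorname{Sing}(u)$ itself is stated as open in [CCHW, §1].

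**Uniqueness.** Uniqueness is known in the following cases:

- quadratic Hamiltonians [B, CY];
- evolution equations in one space dimension [D];
- solutions with $n=2$, away from critical points [CC1];
- locally, for smooth data under a nondegeneracy condition [CH1].

It can fail if the right side of (1) is replaced by its convex hull [S]. For (1) itself the question goes back to [KS], and it is listed as open in [CC2, §6] and in the 2026 survey [CH2].

On non-Euclidean normed spaces, gradient flows of convex functions need not be contractive [OS, O]. Ohta [O] records their uniqueness as an open problem; see also [AGS, p. 4].

### New results

**Theorem A (persistence).** *Let $u$ be a solution and $\gamma$ a characteristic. If $\gamma(s)\in\operatorname{Sing}(u)$, then $\gamma(t)\in\operatorname{Sing}(u)$ for all $t\ge s$. If $H\in C^3$, then on each compact time interval $e^{\kappa t}|E(\gamma(t))|$ is nondecreasing for some $\kappa$.*

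**Theorem B (uniqueness).** *Let $H$ be smooth and $u$ locally semiconcave. Two characteristics $\gamma_1,\gamma_2$ with the same initial point coincide in each of the following cases.*

*(a) $n\le2$; or, for every $t$, the level set of $H(\gamma_1(t),\cdot)$ through $p^\#(\gamma_1(t))$ is a quadric or a point.*

*(b) $n=3$ and $u$ is a solution.*

*(c) $p^\#\circ\gamma_1$ has bounded variation.*

Theorems A and B are local, so they hold on manifolds. The next theorem shows that (a) and (b) are sharp.

**Theorem C (classification).**

*(i) Let $\mathcal H=\mathcal H(p)$ be smooth and Tonelli on $\mathbb R^d$. Characteristics are unique for all solutions of $u_t+\mathcal H(D_xu)=0$ if and only if $d\le2$ or $\mathcal H$ is a quadratic polynomial.*

*(ii) Let $H=H(p)$ be smooth and Tonelli on $\mathbb R^n$, with $\min H<0$. Characteristics are unique for all solutions of $H(Du)=0$ if and only if $n\le3$ or every set $\{H\le c\}$ with $\min H<c<0$ is an ellipsoid.*

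*In all remaining cases there is an entire, concave, Lipschitz solution for which uniqueness fails from every point of a nonempty open set. For this solution, no choice of characteristics depends continuously on the initial point.*

For example, particle trajectories can branch for $u_t+\frac12|D_xu|^2+u_{x_1}^4=0$ in three space dimensions, but not in two.

Now let $\|\cdot\|$ be a norm on $\mathbb R^n$ whose square is smooth with positive definite Hessian away from $0$. The gradient curves of $u$ are the curves (1) for $H=\frac12(\|p\|_*^2-1)$. For $u=-f$ with $f$ convex, they are the curves of maximal slope of $f$.

**Theorem D (normed spaces).**

*(i) Curves of maximal slope are unique for all convex $f:\mathbb R^n\to\mathbb R$ if and only if $n\le2$ or the norm is Euclidean.*

*(ii) The singular set of the distance $d_{\partial\Omega}$ in a bounded open set $\Omega$ is invariant under gradient curves. These curves are unique for all such $\Omega$ if and only if $n\le3$ or the norm is Euclidean.*

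The idea behind Theorems B–D is to measure the separation of two characteristics with the affine metric of the energy level. Up to summable errors, the separation can grow only through the affine cubic form of that level, evaluated on oscillations of the momentum.

## 2. Preliminaries

In §§2–4 we work in a small ball. Replacing $u$ by $u-K|x|^2/2$ and $H(x,p)$ by $H(x,p+Kx)$, we may assume that **$u$ is concave**. All momenta lie in a fixed compact convex set, and $c,C$ denote positive local constants. Define
$$B_x(q,p)=H(x,q)-H(x,p)-H_p(x,p)\cdot(q-p)\asymp|q-p|^2,$$
$$\beta(x,q;y)=u(x)+q\cdot(y-x)-u(y)\ge0\qquad(q\in D^+u(x)).$$
The function $E$ is lower semicontinuous, because $D^+u$ has closed graph.

Let $\gamma$ be a Lipschitz curve and $q\in D^+u(\gamma(t))$. Then $u\circ\gamma-q\cdot\gamma$ has a maximum at $t$. So for a.e. $t$ we have $(u\circ\gamma)'=q\cdot\dot\gamma$ for *all* such $q$. If also $\dot\gamma=H_p(\gamma,p)$ with $p\in D^+u(\gamma)$, then $H_p(\gamma,p)\cdot(q-p)=0$ for all these $q$, and therefore $p=p^\#(\gamma)$.

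Along a characteristic write $p(t)=p^\#(\gamma(t))$ and $E(t)=E(\gamma(t))$. Then, a.e.,
$$\frac d{dt}\beta(x,q;\gamma)=(q-p)\cdot\dot\gamma=H(\gamma,q)-E-B_\gamma(q,p).\tag{2}$$

**Lemma 1.** *Let $f$ be bounded and upper semicontinuous on an interval. Suppose that $\int_s^{s+h}(f-f(s))\ge-o(h^2)$ as $h\downarrow0$, for every $s$ other than the right endpoint. Then $f$ is nondecreasing and right-continuous.*

*Proof.* For $\epsilon>0$, the function $f(t)+\epsilon t$ attains its maximum on any $[a,b]$. By hypothesis it can do so only at $b$. Letting $\epsilon\to0$ gives monotonicity. A nondecreasing upper semicontinuous function is right-continuous. ∎

Write $m[s,t]=m(t)-m(s)$, and let $\operatorname{avg}$ denote the mean over an interval. The next lemma refines the familiar monotonicity of the slope along convex gradient flows [AGS].

**Lemma 2.** *Along a characteristic, $m(t)=Ct-E(t)$ is nondecreasing and right-continuous for large $C$. For $s<t$,*
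$$(t-s)+|E(t)-E(s)|+\operatorname*{avg}_{[s,t]}|p-p(s)|^2\le Cm[s,t],\tag{3}$$
$$|p(t)-p(s)|^2\le Cm[s,2t-s].\tag{4}$$
*In particular $p$ is right-continuous.*

*Proof.* Integrate (2) with $(x,q)=(\gamma(s),p(s))$. Since $\beta\ge0$,
$$\int_s^t\big(E-E(s)+c|p-p(s)|^2\big)\le C_0(t-s)^2 .$$
By Lemma 1, $2C_0t-E$ is nondecreasing and right-continuous. With $m=(2C_0+1)t-E$, the same inequality gives (3). For (4), use (3) to compare both $p(s)$ and $p(t)$ with $p$ on $[t,2t-s]$. ∎

## 3. Persistence of singularities

In this section $u$ is a solution and $\Delta(t)=-E(t)\ge0$.

**Lemma 3.** *Let $(x(\tau),q(\tau))$ be a trajectory of Hamilton's equations with $x(s)=\gamma(s)$, $q(s)\in D^+u(\gamma(s))$ and $H(x,q)=0$. There is a locally uniform $h_0>0$ such that, for $h\le h_0$,*
$$\int_s^{s+h}B_\gamma(q,p)\le(1+Ch)\int_s^{s+h}\Delta .$$

*Proof.* Take $s=0$, and put $z=\gamma-x$ and $\zeta=z(h)$. For $\tilde q\in D^+u(x(\tau)+\zeta)$, strong convexity and Young's inequality give
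$$\begin{aligned}0\ge H(x+\zeta,\tilde q)&\ge H(x+\zeta,q)+H_p(x+\zeta,q)\cdot(\tilde q-q)+c|\tilde q-q|^2\\&\ge-\dot q\cdot\zeta+\dot x\cdot(\tilde q-q)-C|\zeta|^2 .\end{aligned}$$
Hence $\frac d{d\tau}u(x+\zeta)\le q\cdot\dot x+\dot q\cdot\zeta+C|\zeta|^2$ a.e. Also $u(x(0)+\zeta)\le u(\gamma(0))+q(0)\cdot\zeta$. Since $x(h)+\zeta=\gamma(h)$,
$$\int_0^hp\cdot\dot\gamma\le\int_0^hq\cdot\dot x+q(h)\cdot z(h)+C|\zeta|^2=\int_0^h(q\cdot\dot\gamma+\dot q\cdot z)+C|\zeta|^2 .$$
Now $\dot q\cdot z=-H(\gamma,q)+O(|z|^2)$ and $(q-p)\cdot\dot\gamma=H(\gamma,q)+\Delta-B_\gamma(q,p)$. Thus
$$\int_0^hB_\gamma(q,p)\le\int_0^h\Delta+C\sup|z|^2 .$$
Finally $z(0)=0$ and $|\dot z|\le C|z|+C|q-p|$. So $\sup|z|^2\le Ch\int_0^hB_\gamma(q,p)$, and this term can be absorbed on the left. ∎

### Proof of Theorem A

Fix $s$ and write
$$p(s)=\sum_i\lambda_iq_i,\qquad\lambda_i>0,\quad\sum_i\lambda_i=1,\quad q_i\in D^+u(\gamma(s)),\quad H(\gamma(s),q_i)=0.\tag{5}$$
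Let $q_i(\tau)$ be the momenta of the corresponding Hamiltonian trajectories. Put $\bar q(\tau)=\sum\lambda_iq_i(\tau)$ and $a_i(\tau)=q_i(\tau)-\bar q(\tau)$. Then $\sum\lambda_iB_\gamma(q_i,p)=J+B_\gamma(\bar q,p)\ge J$, where
$$J(\tau)=\sum_i\lambda_iB_\gamma(q_i,\bar q)=\sum_i\lambda_i\int_0^1(1-\theta)\,H_{pp}(\gamma,\bar q+\theta a_i)a_i\cdot a_i\,d\theta .$$
At the initial time, $J(s)=\Delta(s)$.

The Hamiltonian vector field is Lipschitz and the trajectories start over the same point. So on $[s,s+h]$ the difference $q_i(\tau)-q_j(\tau)$ changes by at most $Ch|q_i(s)-q_j(s)|$. It follows that
$$\sum\lambda_i|a_i(\tau)-a_i(s)|^2\le Ch^2\sum\lambda_i|a_i(s)|^2 .$$
By uniform continuity of $H_{pp}$, we get $J(\tau)\ge(1-\omega(h))J(s)$ for a modulus $\omega$ that does not depend on $J(s)$. If $H\in C^3$, we may take $\omega(h)=Ch$. After enlarging $\omega$, Lemma 3 gives
$$\operatorname*{avg}_{[s,s+h]}\Delta\ge(1-\omega(h))\,\Delta(s).\tag{6}$$

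Decrease $h_0$ so that $\omega(h_0)\le1/4$, and suppose $\Delta(T)=0$. Since $\Delta+Ct$ is nondecreasing,
$$M=\sup_{T-h_0\le s<T}\frac{\Delta(s)}{T-s}<\infty .$$
By (6), $\frac34\Delta(s)\le\frac12M(T-s)$. Hence $M\le\frac23M$, so $M=0$. Since $h_0$ is uniform on compact time intervals, iteration gives $\Delta=0$ at all times before $T$. This proves the first assertion.

If $H\in C^3$, then (6) and $\Delta(\tau)\ge\Delta(s)-Ch$ give
$$\int_s^{s+h}\big(e^{\kappa(\tau-s)}\Delta(\tau)-\Delta(s)\big)\,d\tau\ge(\kappa/2-C)h^2\Delta(s)-O(h^3).$$
For large $\kappa$, Lemma 1 applies to $e^{\kappa t}\Delta$. ∎

We need one more consequence of Lemma 3. Let $H\in C^3$. By Theorem A, $\sqrt\Delta+Ct$ is nondecreasing. Adding it to $m$, we may assume that $|\sqrt{\Delta(t)}-\sqrt{\Delta(s)}|\le Cm[s,t]$.

**Lemma 4.** *Let $0<t-s\le h_0$, $\delta=\sqrt{\Delta(s)}$ and $\mu=m[s,t]$. Put $a_i=q_i-p(s)$, with $q_i$ as in (5). Then $a_i\cdot H_p(\gamma(s),p(s))=0$ and $|a_i|\asymp\delta$. Moreover,*
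$$\operatorname*{avg}_{[s,t]}|p-p(s)|\le C(\delta+\mu),\qquad a_i\cdot\frac{\gamma(t)-\gamma(s)}{t-s}\ge-C\mu(\delta+\mu).$$

*Proof.* By minimality of $p(s)$, the numbers $a_i\cdot H_p(\gamma(s),p(s))$ are nonnegative. Their weighted sum is zero, so they all vanish. Hence $B_{\gamma(s)}(q_i,p(s))=\delta^2$ and $|a_i|\asymp\delta$.

Since $t-s\le C\mu$, Lemma 3 bounds the mean of $B_{\gamma(\tau)}(q_i(\tau),p(\tau))$ by $\delta^2+C\mu(\delta+\mu)$. So the mean of $|q_i(\tau)-p(\tau)|$ is at most $C(\delta+\mu)$, which gives the first inequality.

The gradient of $B_x(q,p)$ in $(x,q)$ is $O(|q-p|)$. Freezing these two variables at time $s$ therefore gives
$$\operatorname*{avg}_{[s,t]}B_{\gamma(s)}(q_i,p(\tau))\le\delta^2+C\mu(\delta+\mu).$$
On the other hand, with $x=\gamma(s)$,
$$B_x(q_i,p(\tau))=\delta^2+B_x(p(s),p(\tau))-a_i\cdot H_p(x,p(\tau))\ge\delta^2-a_i\cdot\dot\gamma(\tau)-C\mu\delta .$$
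Averaging gives the second inequality. ∎

## 4. Proof of Theorem B

It suffices to show that the two curves agree for a short time. Let $\bar x$ be their initial point and $\bar p=p^\#(\bar x)$.

Suppose first that $H_p(\bar x,\bar p)=0$. Along either curve,
$$0\le\beta(\bar x,\bar p;\gamma(t))\le\int_0^t\big(-c|p-\bar p|^2+C|p-\bar p||\gamma-\bar x|\big).$$
Since $|\dot\gamma|\le C|p-\bar p|+C|\gamma-\bar x|$, we obtain $\int_0^t|\dot\gamma|^2\le C\int_0^t|\gamma-\bar x|^2\le Ct^2\int_0^t|\dot\gamma|^2$. So both curves are constant. From now on, $H_p(\bar x,\bar p)\ne0$.

### Step 1. Coordinates and the cubic form

Put $d=n-1$. Choose linear coordinates $x=(t,y)$ and $p=(p^0,\pi)$ in $\mathbb R\times\mathbb R^d$, with $\bar x=0$ and $H_{p^0}(\bar x,\bar p)>0$. Near $(\bar x,\bar p)$ we use the coordinates $Z=(x,E,\pi)$, where $E=H(x,p)$. Then $p^0=-F(Z)$ for a smooth $F$. Primes on $F$ denote derivatives in $\pi$. We have
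$$F''>0,\qquad H_p/H_{p^0}=(1,V),\quad\text{where }V=F'.$$
Define $Q=(F'')^{-1}$, $\ell=\frac1{d+2}D_\pi\log\det F''$, and
$$A(a,b,c)=F'''(a,b,c)-\ell(a)F''(b,c)-\ell(b)F''(c,a)-\ell(c)F''(a,b).$$
Thus $A$ is the trace-free part of $F'''$ with respect to $F''$, and it vanishes when $d=1$. Up to a nonzero factor, it is the Fubini–Pick cubic form of the energy level. We use the classical theorem of Maschke, Pick and Berwald [NS, Ch. II]:

> For $d\ge2$, the cubic form of a connected nondegenerate hypersurface in $\mathbb R^{d+1}$ vanishes identically if and only if the hypersurface lies in a quadric.

For $\xi\in\mathbb R^d\setminus\{0\}$, put
$$\Psi(Z,\xi)=\log(Q\xi\cdot\xi)+\tfrac1{d+2}\log\det F''=2\log|\xi|+O(1).$$
Differentiating in $\pi$ gives
$$\Psi_\pi(Z,\xi)\cdot w=-\frac{A(w,Q\xi,Q\xi)+2\ell(Q\xi)\,w\cdot\xi}{Q\xi\cdot\xi}.\tag{7}$$

By Lemma 2, both momenta $p_j$ stay near $\bar p$ for a short time. We make a bi-Lipschitz change of time on each curve so that $\gamma_j(t)=(t,y_j(t))$ and $\dot y_j=V(Z_j)$. It suffices to prove $y_1=y_2$, because the original time is $\int dt/H_{p^0}(\gamma,p^\#(\gamma))$. In particular the case $n=1$ is settled.

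Let $m$ be the sum of the monotone functions of the two curves. Estimates (3) and (4) hold in the new time, with $Z_j$ in place of $p$. In case (b), Lemma 4 also remains valid. Put
$$\xi=y_2-y_1,\qquad r=|\xi|,\qquad g=(\pi_1-\pi_2)\cdot\xi=\beta(\gamma_1,p_1;\gamma_2)+\beta(\gamma_2,p_2;\gamma_1)\ge0 .$$

### Step 2. The gap $g$ controls the difference of the momenta

We claim that, for $h\ge r(s)$,
$$|E_1-E_2|(s)+|Z_1-Z_2|^2(s)\le C\big(g(s)/h+m[s,s+h]\big).\tag{8}$$
By symmetry assume $E_1(s)\le E_2(s)$. Apply (2) along $\gamma_2$ with $(x,q)=(\gamma_1(s),p_1(s))$. In the new time its right side is multiplied by a factor comparable to $1$. On $[s,s+h]$, that right side is at most
$$-|E_1-E_2|(s)-c|p_1(s)-p_2(\tau)|^2+Cm[s,s+h].$$
The initial value of $\beta$ is at most $g(s)$, and its final value is nonnegative. Integrate, and use (3) to replace $p_2(\tau)$ by $p_2(s)$. This proves (8).

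### Step 3. A partition at the scale of the separation

Let $N\ge2$ be large. **The constants $c,C$ below do not depend on $N$ or on the partition.** By right-continuity of the momenta, choose $T$ so that $|\dot\xi|\le1/(100N)$ on $[0,2T]$.

Suppose $r(b)>0$ for some $b\le T$. Let $a_0$ be the last zero of $r$ before $b$, and take $a\in(a_0,b)$. Define
$$t_0=a,\qquad r_k=r(t_k),\qquad t_{k+1}=t_k+Nr_k,\qquad I_k=[t_k,t_{k+1}].$$
On $I_k$ we have $|r-r_k|\le r_k/100$, and also $t_{k+1}\le1.01\,t_k$. Let $K$ be the first index with $t_K\ge b$. It is finite because $\min_{[a,b]}r>0$. For $k<K$, put
$$\mu_k=m[t_k,t_{k+5}],\qquad\varepsilon_k=\frac{\Gamma_k+\Gamma_{k+1}}N+N\mu_k,\qquad\text{where }\Gamma_k=\int_{I_k}\frac g{r^2}.$$

Choose $s_k\in I_k$ with $g(s_k)\le\operatorname{avg}_{I_k}g$. Write
$$Z^k=Z_1(s_k),\qquad\xi_k=\xi(s_k),\qquad w_k=\pi_1(s_{k+1})-\pi_1(s_k).$$
We have $\sum\mu_k\le C$. Since $g\le Cr$, we also have $\Gamma_0,\Gamma_K\le CN$. Therefore
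$$\sum_{k<K}\varepsilon_k\le\frac2N\int_{s_0}^{s_K}\frac g{r^2}+CN.\tag{9}$$

By (4), the oscillation of $Z_1$ on $I_k\cup I_{k+1}$ is at most $C\sqrt{\mu_k}$. The choice of $s_k$, and (8) with $h=Nr_k$, give
$$g(s_k)+g(s_{k+1})+\int_{I_k\cup I_{k+1}}\big(\mu_k+|E_1-E_2|+|Z_1-Z_2|^2\big)\le Cr_k\varepsilon_k.\tag{10}$$
Since $\sqrt{\mu_k}\,|\dot\xi|\le C(\mu_k+|Z_1-Z_2|^2)$, it follows that
$$\sqrt{\mu_k}\,|\xi_{k+1}-\xi_k|\le Cr_k\varepsilon_k.\tag{11}$$

On $[s_k,s_{k+1}]$ we have $r\le C\mu_k$, so Taylor's formula gives
$$\dot\xi=F''(Z^k)(\pi_2-\pi_1)+O\big(\mu_k+|E_1-E_2|+|Z_1-Z_2|^2\big).$$
The leading term has scalar product $-g$ with $Q(Z^k)\xi$. Integrating $\frac d{dt}\Psi(Z^k,\xi)$ and using (10), we get
$$\Psi(Z^k,\xi_{k+1})-\Psi(Z^k,\xi_k)\le-c\int_{s_k}^{s_{k+1}}\frac g{r^2}+C\varepsilon_k .$$
The $Z$-derivatives of $\Psi$ are bounded uniformly in $\xi$. The $x$ and $E$ components of $Z^{k+1}-Z^k$ are $O(\mu_k)$, and so is $|w_k|^2$. Hence, with $X_k=\Psi_\pi(Z^k,\xi_{k+1})\cdot w_k$,
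$$\Psi(Z^{k+1},\xi_{k+1})-\Psi(Z^k,\xi_k)\le-c\int_{s_k}^{s_{k+1}}\frac g{r^2}+C\varepsilon_k+X_k.\tag{12}$$

We show below that in all three cases
$$\sum_{k<K}|X_k|\le C+C\sum_{k<K}\varepsilon_k.\tag{13}$$
Granting this, sum (12) and use (9). If $N$ was chosen large enough, the integral of $g/r^2$ has a negative coefficient. Hence $\log\big(r(s_K)/r(s_0)\big)\le CN$, that is, $r(b)\le e^{CN}r(a)$. Letting $a\downarrow a_0$ gives a contradiction.

In case (c), (13) follows from $|X_k|\le C|w_k|$. It remains to treat (a) and (b).

### Step 4. Momentum increments are almost orthogonal to $\xi$

For $\{s,t\}=\{s_k,s_{k+1}\}$ we have
$$\begin{aligned}0&\le\beta(\gamma_1(t),p_1(t);\gamma_2(s))\\&=\beta(\gamma_1(t),p_1(t);\gamma_1(s))+\beta(\gamma_1(s),p_1(s);\gamma_2(s))+(\pi_1(t)-\pi_1(s))\cdot\xi(s).\end{aligned}$$
In the last line, the first term is at most $CNr_k\mu_k$ by (2)–(4), and the second is at most $g(s)$. The two orders of $s,t$ therefore give
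$$w_k\cdot\xi_k\ge-Cr_k\varepsilon_k,\qquad w_k\cdot\xi_{k+1}\le Cr_k\varepsilon_k .$$
By (11) and $|w_k|\le C\sqrt{\mu_k}$,
$$|w_k\cdot\xi_{k+1}|\le Cr_k\varepsilon_k.\tag{14}$$
In case (a), $A$ vanishes at $Z^k$. Then (7) and (14) give $|X_k|\le C\varepsilon_k$, which proves (13).

### Step 5. For solutions with $n=3$, the shock controls the other direction

Now $d=2$, and $\wedge$ denotes the determinant of two plane vectors. For $s<t$, put
$$\eta=\frac{y_1(t)-y_1(s)}{t-s}-V(Z_1(s)),\qquad\mu=m[s,t].$$
We claim that
$$|\xi(s)\wedge\eta|\le C\big(g(s)+r(s)\mu\big).\tag{15}$$

Apply Lemma 4 to $\gamma_1$, and write $a_i=(a_i^0,\alpha_i)$. Since $a_i\cdot(1,V(Z_1(s)))=0$, we obtain
$$|\alpha_i|\asymp\delta,\qquad|\eta|\le C(\delta+\mu),\qquad\alpha_i\cdot\eta\ge-C\mu(\delta+\mu).$$
If $\delta\le\mu$, the bound on $|\eta|$ proves (15). So assume $\delta>\mu$.

Concavity gives $(q_i-p_2(s))\cdot(\gamma_2(s)-\gamma_1(s))\ge0$, that is, $\alpha_i\cdot\xi(s)\ge-g(s)$. Because $\sum\lambda_i\alpha_i=0$, these one-sided bounds imply
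$$\sum\lambda_i|\alpha_i\cdot\xi(s)|\le2g(s),\qquad\sum\lambda_i|\alpha_i\cdot\eta|\le C\mu\delta .$$
Any three vectors in the plane satisfy $|\alpha|\,|\xi\wedge\eta|\le|\alpha\cdot\xi||\eta|+|\alpha\cdot\eta||\xi|$. Average this over $i$ and divide by $\delta$ to get (15).

Let $W$ be the mean of $\dot y_1$ on $I_{k+2}$, and let $j\in\{k,k+1\}$. Apply (15) with $s=s_j$ and $t=t_{k+2},t_{k+3}$. Multiplying by $t-s$ and subtracting gives
$$|\xi_j\wedge(W-V(Z^j))|\le Cr_k\varepsilon_k .$$
By (3), $|W-V(Z^k)|\le C\sqrt{\mu_k}$, so (11) allows us to replace $\xi_k$ by $\xi_{k+1}$ here. Subtract the two resulting estimates. Since $V(Z^{k+1})-V(Z^k)=F''(Z^k)w_k+O(\mu_k)$, we find
$$|\xi_{k+1}\wedge F''(Z^k)w_k|\le Cr_k\varepsilon_k.\tag{16}$$

For a unit vector $e$, the map $w\mapsto(e\cdot w,\ e\wedge F''w)$ has determinant $F''(e^\perp,e^\perp)\ge c$. Thus (14) and (16) give $|w_k|\le C\varepsilon_k$. This proves (13) in case (b), and with it Theorem B. ∎

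## 5. Branching

**Proposition 5.** *Let $G\in C^\infty(\mathbb R^3)$ satisfy $D^2G>0$. Suppose that $DG(\bar p)\ne0$ and that the level surface through $\bar p$ has nonzero cubic form at $\bar p$. Then there is a concave Lipschitz function $u$ on $\mathbb R^3$, with $u(0)=0$, having two $C^1$ characteristics for $G$ that start at $0$ and meet nowhere else. Their momenta are smooth for positive times and tend to $\bar p$ at time $0$.*

*Proof.* We use the notation of Step 1 in §4, now with $Z=(E,\pi)$. Write $P(Z)=(-F(Z),\pi)$ and $\bar p=P(\bar E,\bar\pi)$. After a linear change of $y$, we may assume $F''(\bar E,\bar\pi)=I$. We construct two curves, parametrized by the first coordinate $t\in[0,T]$ with $T$ small, and then construct $u$.

**The first curve.** Put $\nu(\theta)=(\cos\theta,\sin\theta)$ and $e(\theta)=(-\sin\theta,\cos\theta)$. With all tensors evaluated at $(\bar E,\bar\pi)$, let $\rho(\theta)=A(\nu,\nu,\nu)$. Since $A$ is nonzero and trace-free, $\rho$ is a nonzero linear combination of $\cos3\theta$ and $\sin3\theta$, and
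$$F'''(\nu,e,e)=-\rho+\ell(\nu).$$
In particular $\rho\nu$ has mean zero, while $\rho^2-\rho\,\ell(\nu)$ has mean $\kappa>0$.

For a continuous periodic function $\varphi$ of mean zero, integration by parts shows that the following improper integral converges and satisfies
$$\int_0^ts^{-4/3}\varphi(1/s)\,ds=O(t^{2/3}).\tag{17}$$
Define $Z_1=(E_1,\pi_1)$ by
$$E_1(t)=\bar E-t^{1/4},\qquad\pi_1(t)=\bar\pi+\int_0^ts^{-4/3}(\rho\nu)(1/s)\,ds .$$
Put $p_1=P(Z_1)$ and $\gamma_1(t)=\big(t,\int_0^tV(Z_1)\big)$.

**The separation.** From now on $Q=Q(Z_1(t))$ and $e=e(1/t)$. Since $Z_1(t)-Z_1(0)=O(t^{1/4})$,
$$\Lambda(t):=\frac{\dot Qe\cdot e}{Qe\cdot e}=t^{-4/3}\big(\rho^2-\rho\,\ell(\nu)\big)(1/t)+O(t^{-13/12}).$$
Fix a small $T_0>0$, and define
$$R(t)=\exp\Big(-t-\frac12\int_t^{T_0}\Lambda\Big),\qquad\xi=\frac{R\,e}{\sqrt{Qe\cdot e}},\qquad\xi(0)=0 .$$
By (17), $R=\exp\big(-\frac32\kappa t^{-1/3}+O(t^{-1/12})\big)$. So $R$ tends to zero faster than every power of $t$.

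Write $O^*(R^j)$ for a quantity bounded by $Ct^{-M}R(t)^j$ for some fixed $C,M$. Then $\xi$ and each of its derivatives are $O^*(R)$. From $\nu\perp e$, and by differentiating $Q\xi\cdot\xi=R^2$, we get
$$\dot\pi_1\cdot\xi=0,\qquad Q\dot\xi\cdot\xi=-R^2.\tag{18}$$

**The second curve.** For small $\zeta\in\mathbb R^2$, consider the following equations for $\tilde Z$:
$$V(\tilde Z)=V(Z)+\zeta,\qquad(P(\tilde Z)-P(Z))\cdot(1,V(\tilde Z))=0 .$$
Their linearization at $\tilde Z=Z$ is $(\delta E,\delta\pi)\mapsto(V_E\,\delta E+F''\delta\pi,\ -F_E\,\delta E)$. It is invertible because $F_E=-1/G_{p^0}\ne0$. So there is a smooth solution
$$\tilde Z=\Theta(Z,\zeta)=Z+(0,Q(Z)\zeta)+O(|\zeta|^2).$$
Put $Z_2=\Theta(Z_1,\dot\xi)$, $p_2=P(Z_2)$ and $\gamma_2=\gamma_1+(0,\xi)$. Then
$$\dot\gamma_2=(1,V(Z_2)),\qquad(p_2-p_1)\cdot\dot\gamma_2=0,\qquad\pi_2-\pi_1=Q\dot\xi+O^*(R^2).\tag{19}$$
Moreover, $Z_2-Z_1$ and each of its derivatives are $O^*(R)$.

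**The concave function.** Put $u_j(t)=\int_0^tp_j\cdot\dot\gamma_j$ and
$$u(x)=\min_{i\in\{1,2\},\ s\in[0,T]}\big[u_i(s)+p_i(s)\cdot(x-\gamma_i(s))\big].\tag{20}$$
We will show that, for small $T\le T_0$ and all $i,j,s,t$,
$$\beta_{ij}(s,t):=u_i(s)+p_i(s)\cdot(\gamma_j(t)-\gamma_i(s))-u_j(t)\ge0.\tag{21}$$
This gives $u(\gamma_j(t))=u_j(t)$ and $p_j(t)\in D^+u(\gamma_j(t))$. Since $\dot\gamma_j=DG(p_j)/G_{p^0}(p_j)$, both curves become characteristics after a change of time. They meet only at $0$, because $\xi(t)\ne0$ for $t>0$. So (21) proves the proposition.

*Two points on the same curve.* For both $j$ we have
$$\dot E_j\le-\tfrac15t^{-3/4},\qquad|\dot\pi_j|\le Ct^{-4/3},\qquad|\pi_j-\bar\pi|\le Ct^{2/3}.$$
With $\sigma=\max(s,\tau)$, it follows that
$$|E_j(s)-E_j(\tau)|\ge\tfrac15\sigma^{-3/4}|s-\tau|,\qquad|\pi_j(s)-\pi_j(\tau)|^2\le C\sigma^{-2/3}|s-\tau| .$$
To see the second inequality when $\min(s,\tau)\ge\sigma/2$, multiply the amplitude and derivative bounds. Otherwise the amplitude bound alone suffices.

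Since $3/4>2/3$, Taylor's formula gives, uniformly as $T\to0$,
$$(p_j(s)-p_j(\tau))\cdot DG(p_j(\tau))=(1+o(1))\,(E_j(s)-E_j(\tau)).$$
For small $T$, the quantity $(p_j(s)-p_j(\tau))\cdot\dot\gamma_j(\tau)$ therefore has the sign of $\tau-s$ and modulus at least $2|\tau-s|$. Its integral from $s$ to $t$ is $\beta_{jj}(s,t)$. Hence
$$\beta_{jj}(s,t)\ge(t-s)^2.\tag{22}$$

*Two points at the same time.* By (18) and (19),
$$\frac d{dt}\beta_{12}(t,t)=(p_1-p_2)\cdot\dot\gamma_2+\dot\pi_1\cdot\xi=0 .$$
Consequently
$$\beta_{12}(t,t)=0,\qquad\beta_{21}(t,t)=(\pi_1-\pi_2)\cdot\xi=R^2+O^*(R^3)\ge R^2/2.\tag{23}$$

*All remaining pairs.* For $i\ne j$,
$$\beta_{ij}(s,t)=\beta_{ii}(s,t)+\beta_{ij}(t,t)\pm(\pi_i(s)-\pi_i(t))\cdot\xi(t).\tag{24}$$
For $t=0$ this is nonnegative by (22). For $t>0$ and all $s\in[0,T]$ we have, with a fixed $M$,
$$|\pi_i(s)-\pi_i(t)-(s-t)\dot\pi_i(t)|\le Ct^{-M}(s-t)^2 .$$
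This follows from the polynomial bound on $\ddot\pi_i$ when $s\ge t/2$, and from $|s-t|\ge t/2$ otherwise. So, for small $T$, the last term of (24) has modulus at most
$$|s-t|\,|\dot\pi_i(t)\cdot\xi(t)|+\tfrac12(s-t)^2\le(s-t)^2+\tfrac12|\dot\pi_i(t)\cdot\xi(t)|^2 .$$
The final square is $0$ for $i=1$, and it is $O^*(R^4)$ for $i=2$. In both cases (22) and (23) give (21). ∎

## 6. Proofs of Theorems C and D

### Theorem C

The positive assertions follow from Theorem B, because $E\le0$ for solutions. In (ii), note that $\{H\le0\}$ is a limit of the lower sublevel sets, so it is an ellipsoid if they are.

For the negative assertions, $n\ge4$, and in case (i) we put $H=e^{p^0+\mathcal H}-1$. Given linear coordinates $x=(w,z)\in\mathbb R^3\times\mathbb R^{n-3}$ with dual coordinates $(p,q)$, define
$$G(p)=\min_qH(p,q)=H(p,q(p)).$$
In case (i), time is taken as one of the coordinates $w$. Then $q(\cdot)$ and $G$ are smooth, $D^2G>0$, and $DH(p,q(p))=(DG(p),0)$.

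**Choice of coordinates.** We choose them so that some negative level of $G$ is not a quadric.

In case (ii), the sublevel sets of $G$ are projections of those of $H$. Suppose all three-dimensional projections of a convex body are ellipsoids. Then the odd part of its support function is linear, and the square of the even part satisfies the parallelogram law. So the body is an ellipsoid. A suitable projection therefore exists.

In case (i), the Legendre transform $L$ of $\mathcal H$ is not quadratic. So its restriction to some plane $\Pi$ through $0$ is not quadratic. Take $\{z=0\}=\mathbb R_t\times\Pi$. Up to a reflection, the levels of $G$ are translates of the graph of $(L|_\Pi)^*$, which is superlinear and not quadratic. This graph lies in no quadric. Indeed, a complete strongly convex quadric surface is an ellipsoid, a sheet of a hyperboloid or a paraboloid, and only a paraboloid with vertical axis is a superlinear graph.

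By the Maschke–Pick–Berwald theorem, Proposition 5 applies at some $\bar p$ with $G(\bar p)<0$.

**Lifting to a solution.** Take $T$ so small that $G(p_i(s))<0$ on $[0,T]$. In the notation of (20), define
$$U(w,z)=\min\big\{u_i(s)+p_i(s)\cdot(w-\gamma_i(s))+q\cdot z\ :\ i=1,2,\ s\in[0,T],\ H(p_i(s),q)=0\big\}.$$
This is a minimum of affine functions whose slopes form a compact set $\mathcal P\subset\{H=0\}$. So $U$ is a concave Lipschitz solution, and $U(w,0)=u(w)$.

The set $D^+U(\gamma_j(t),0)$ contains every $(p_j(t),q)$ on $\{H=0\}$. By convexity it contains $(p_j(t),q(p_j(t)))$. Thus the two curves, embedded in $\{z=0\}$ and reparametrized, are characteristics of $U$. We still call them $\gamma_j$.

**An open set of initial points.** Put $\bar P=(\bar p,q(\bar p))$ and $v=DH(\bar P)=(DG(\bar p),0)$. Choose $\alpha$ slightly larger than $\bar P\cdot v$, so that the minimum point $P^*$ of $H$ on the compact convex set
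$$\mathcal K=\{P:\ H(P)\le0,\ P\cdot v=\alpha\}$$
has $H(P^*)<0$. Then $DH(P^*)=\lambda v$, and monotonicity of $DH$ gives $\lambda\ge1$. We may take $T$ so small that $P\cdot v<\alpha$ for all $P\in\mathcal P$.

Let $k(x)=\min_{P\in\mathcal K}P\cdot x$ and $\tilde U=\min(U,k)$. The extreme points of $\mathcal K$ lie on $\{H=0\}$, so $\tilde U$ is again a concave Lipschitz solution. Since $\gamma_j(t)=tv+o(t)$, for small $t>0$ we have
$$U(\gamma_j(t))=t\bar P\cdot v+o(t)<\alpha t+o(t)=k(\gamma_j(t)).$$
So both curves are characteristics of $\tilde U$ for a short time. Also $U(0)=0$ implies $U(x)\ge\min_{P\in\mathcal P}P\cdot x$. Hence $\tilde U=k$ on an open convex cone containing $-v$.

Let $x$ be close to $-v$, and let $P\in\mathcal K$ attain $k(x)$. The Lagrange conditions are
$$x+av+b\,DH(P)=0,\qquad b\ge0,\qquad bH(P)=0 .$$
Pair the first equation with $P-P^*$, which annihilates $v$. By convexity, $b|H(P^*)|\le C|x+v|$. So $b$ is small and $a$ is close to $1$.

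The Lagrange conditions hold with the same $P$ along $x+\tau DH(P)$, $0\le\tau\le b$. This segment is therefore a characteristic ending at $-av$. From there, the segment with velocity $DH(P^*)$ is a characteristic that reaches $0$. It can then be continued along either $\gamma_1$ or $\gamma_2$. So uniqueness fails from every $x$ near $-v$.

**No continuous selection.** The momenta of $\gamma_j$ are smooth for positive times. Fix a small $\tau>0$. By Theorem B(c), for small $\epsilon>0$ every characteristic from $\gamma_j(\epsilon)$ is at $\gamma_j(\epsilon+\tau)$ after time $\tau$. As $\epsilon\to0$, both initial points tend to $0$, while the endpoints tend to $\gamma_1(\tau)\ne\gamma_2(\tau)$. ∎

### Theorem D

The Hamiltonian $H=\frac12(\|p\|_*^2-1)$ need not be smooth at $p=0$. For every $\epsilon\in(0,1)$, however, there is a smooth Tonelli $H_\epsilon$ equal to $H$ on $\{\|p\|_*\ge\epsilon\}$. To obtain it, take a regularized maximum of $H$ and $-\frac12+\epsilon'(1+|p|^2)$ with $\epsilon'$ small. Thus Theorems A and B apply near every point where $0\notin D^+u$.

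If $0\in D^+u(\gamma(0))$, semiconcavity gives
$$\int_0^t\|\dot\gamma\|^2=u(\gamma(t))-u(\gamma(0))\le Ct\int_0^t\|\dot\gamma\|^2$$
for small $t$, so $\gamma$ is constant. The distance $d_{\partial\Omega}$ is a locally semiconcave solution in $\Omega$, and the points where $0\in D^+d_{\partial\Omega}$ are singular. This proves all the positive assertions.

Suppose the norm is not Euclidean, so that $\{\|p\|_*=1/2\}$ is not an ellipsoid. Use $H_{1/4}$ at this level. If $n=3$, Proposition 5 gives branching for the convex function $-u$. If $n\ge4$, the lifting above gives branching for the convex function $-U$. In both cases the momenta along the curves have dual norm close to $1/2$, where $H_{1/4}=H$. This proves (i).

For $n\ge4$, the affine functions defining $U$ have slopes of dual norm $1$. So on the convex set $\{U>-1\}$, the function $U+1$ is the distance to the boundary. Intersecting this set with a large ball does not change the distance near $0$. Hence uniqueness fails in a bounded convex domain, which proves (ii). ∎

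**Scope.** The branching solutions have nonsmooth data, and we make no claim about branching for smooth initial or boundary data. Theorem A concerns the inclusion (1), not its convexification.
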